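\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\Nil}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\W}{\mathcal W}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\title{\bf Diameters of sets of permutations,\\ Bruhat order and weak order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
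We determine, for all $n$ and $D$, the largest size of a set of permutations in $S_n$ any two of which differ by at most $D$ adjacent transpositions. For $D<\binom n2$ it is attained by a ball if $D$ is even, and by the union of two adjacent balls if $D$ is odd. This is the analogue for permutations of Kleitman's diameter theorem, and proves a conjecture of Buzaglo and Etzion. We also prove the analogues for the weak order of Katona's intersection theorem and, for every rank up to the middle one, of the Erd\H{o}s--Ko--Rado theorem. The results hold for all direct products of symmetric groups, and hence apply to Wachs permutations.
\end{abstract}

\section{Introduction}

The distance between two permutations in the Hasse diagram of the weak order, known as the Kendall $\tau$-distance, is the number of pairs that they arrange in opposite ways. It plays for rankings the role that the Hamming distance plays for subsets. For subsets, a classical theorem of Kleitman \cite{Kle}, closely related to the intersection theorems of Erd\H{o}s, Ko and Rado \cite{EKR} and of Katona \cite{Kat}, says that the largest size of a family with a given diameter is attained by a ball or by the union of two adjacent balls. The same question for permutations was studied by Buzaglo and Etzion \cite{BE} in connection with permutation codes, where a set of bounded diameter is called an anticode. They settled it for some special diameters, including $2$ and $3$, and conjectured that the answer is always the same as for subsets. An Erd\H{o}s--Ko--Rado theorem for the elements of rank $k$ in the weak order of $S_n$ was proved by Fishel, Hurlbert, Kamat and Meagher \cite{FHKM} when $n$ is large with respect to $k$ (see also \cite{BL}). In this work we prove the conjecture of Buzaglo and Etzion, and we prove the Erd\H{o}s--Ko--Rado theorem for all $k\leq\frac12\binom n2$. More precisely, we show that if $A\subseteq S_n$ has diameter at most $D<\binom n2$ then
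\[
|A|\leq [q^r]\,\frac{[n]_q!}{1-q}\quad\mbox{if } D=2r,\qquad
|A|\leq 2\,[q^r]\,\frac{[n]_q!}{1-q^2}\quad\mbox{if } D=2r+1,
\]
and that these bounds are attained. We work with an arbitrary direct product of symmetric groups. This generality includes the original theorems on subsets, as well as the right weak order on Wachs permutations, whose structure was determined by Brenti and Sentinelli in \cite{BS}.

The proof uses both the Bruhat order and the weak order. Its outline, a compression followed by an inequality between pairs of ranks, is that of \cite{Kle} and \cite{Kat}. Here compression leads to an order ideal of the Bruhat order. We compare the ranks of this ideal by means of the $\mathfrak{sl}_2$-action with which Gaetz and Gao \cite{GG} proved that the weak order of $S_n$ is strongly Sperner, in the polynomial form given to it by Hamaker, Pechenik, Speyer and Weigandt \cite{HPSW}. The main point is that the Weyl element of this action sends each permutation to its antipode, up to a unitriangular correction and a sign. When the diameter is odd one rank is left over. We bound it by an inertia argument, as is often done for intersecting families (see, e.g., \cite{GM}). The signature that is needed comes from identifying the nilCoxeter algebra, as a module over the commutative subalgebra of Fomin and Stanley \cite{FS}, with the cohomology of a resolution of a Schubert variety, and applying a theorem of de Cataldo and Migliorini \cite{dCM}.

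The paper is arranged as follows. Section 2 fixes the notation and states the known results on which we rely. In \S 3 we reduce the problem to order ideals of the Bruhat order (Proposition \ref{compression}), prove an inequality for the ranks of such ideals (Theorem \ref{ranks}), and settle the case of even diameter (Theorem \ref{even}). In \S 4 we prove the Hodge--Riemann relations for the nilCoxeter algebra (Theorem \ref{HR}), and deduce the Erd\H{o}s--Ko--Rado theorem (Theorem \ref{ekr}) and the general case (Theorem \ref{main}). In \S 5 we give applications to intersecting families and to Wachs permutations. We end in \S 6 with some problems that remain open.

\section{Preliminaries}

We let $[n]:=\{1,\ldots,n\}$ and $[n]_q!:=\prod_{i=1}^n(1+q+\cdots+q^{i-1})$, and write $[q^r]P$ for the coefficient of $q^r$ in a power series $P$. Our reference for Coxeter groups is \cite{BB}. Throughout the paper
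\[
W:=S_{n_1}\times\cdots\times S_{n_p}
\]
is a direct product of symmetric groups. We denote by $S$ the set of adjacent transpositions of the factors, by $T$ the set of all their transpositions, by $e$ the identity, by $\ell$ the length function, and by $w_0$ the longest element. We let $N:=\ell(w_0)=|T|$. The Bruhat order is denoted by $\leq$ and the right weak order by $\leq_R$. For $A\subseteq W$ we let $A_k:=\{w\in A:\ell(w)=k\}$, and we define
\[
f_k:=|W_k|,\qquad g_k:=\sum_{i=0}^k(-1)^{k-i}f_i,\qquad
W(q):=\sum_{k}f_kq^k=\prod_{a=1}^p[n_a]_q!,
\]
with $f_{-1}=g_{-1}=0$.

For $w\in W$ let $T_L(w):=\{t\in T:\ell(tw)<\ell(w)\}$. If $w\in S_n$ and $a<b$ then $(a,b)\in T_L(w)$ exactly when $b$ precedes $a$ in the one-line notation of $w$. Recall that $|T_L(w)|=\ell(w)$, that $T_L(ww_0)=T\setminus T_L(w)$, and that $u\leq_R v$ if and only if $T_L(u)\subseteq T_L(v)$ (see \cite[Chaps.~1--3]{BB}). The \emph{distance} between $u,v\in W$ is
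\[
d(u,v):=\ell(u^{-1}v)=|T_L(u)\,\triangle\,T_L(v)|,
\]
and $\diam(A):=\max\{d(u,v):u,v\in A\}$, with $\diam(\varnothing):=0$. Thus
\begin{equation}\label{disjoint}
T_L(u)\cap T_L(v)=\varnothing\iff d(u,v)=\ell(u)+\ell(v)\iff v\leq_R uw_0 .
\end{equation}
The following is \cite[Lemma 2.2.10]{BB}.

\begin{lem}\label{xty}
If $u,v\in W$ and $t\in T$ satisfy $u<ut$ and $v<tv$, then $uv<utv$.
\end{lem}

Fix $s\in S$. For $r\geq0$ we define
\[
K_{2r}:=\{w\in W:\ell(w)\leq r\},\qquad
K_{2r+1}:=K_{2r}\cup\{w\in W_{r+1}:s\in T_L(w)\}.
\]
So $K_{2r}$ is the ball of radius $r$ centered at $e$, and $K_{2r+1}$ is the union of the balls of radius $r$ centered at $e$ and at $s$. Clearly
\begin{equation}\label{union}
|T_L(u)\cup T_L(v)|\leq D\qquad\mbox{for all } u,v\in K_D,
\end{equation}
so $\diam(K_D)\leq D$. The map $w\mapsto sw$ is a bijection from $\{w\in W_{k}:s\in T_L(w)\}$ to $\{w\in W_{k-1}:s\notin T_L(w)\}$. Hence, by induction on $k$,
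\begin{equation}\label{star}
|\{w\in W_k:s\in T_L(w)\}|=g_{k-1}.
\end{equation}
It follows that
\begin{equation}\label{sizes}
|K_{2r}|=\sum_{i=0}^rf_i=[q^r]\frac{W(q)}{1-q},\qquad
|K_{2r+1}|=g_r+\sum_{i=0}^rf_i=2\,[q^r]\frac{W(q)}{1-q^2}.
\end{equation}

For $A\subseteq W$ let $\QQ A$ be the vector space with basis $A$. The \emph{support} $\supp(a)$ of $a\in\QQ W$ is the set of elements that occur in $a$ with nonzero coefficient. Define a linear operator $E$ on $\QQ W$ by
\[
E(w):=\sum_{s\in S,\ w<ws}c_s\,ws,
\]
where $c_s:=i$ if $s$ is the transposition $s_i=(i,i+1)$ of one of the factors. The next result is proved in \cite[\S 2]{GG} for $W=S_n$. The general case follows by adding the operators of the factors.

\begin{thm}\label{sl2}
There is a linear operator $F$ on $\QQ W$ such that, for all $w\in W$, $F(w)$ is a linear combination of elements covered by $w$ in Bruhat order, and $(EF-FE)(w)=(2\ell(w)-N)\,w$.
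\end{thm}

So $\QQ W$ is a representation of $\mathfrak{sl}_2$. For $0\leq m\leq N/2$ let
\[
P_m:=\{a\in\QQ W_m:F(a)=0\}=\{a\in\QQ W_m:E^{N-2m+1}(a)=0\}.
\]
Then
\begin{equation}\label{lefdec}
\QQ W_j=\bigoplus_{m\leq\min\{j,N-j\}}E^{j-m}(P_m).
\end{equation}
Moreover, if $a\in P_m$ and $0\leq i\leq N-2m$, then $F^iE^i(a)$ is a nonzero multiple of $a$, and $F^{i+1}E^i(a)=0$.

Let $\R_n$ be the space spanned by the monomials $x_1^{a_1}\cdots x_n^{a_n}$ with $0\leq a_i\leq n-i$ for all $i$. Let $\partial_iG:=(G-s_iG)/(x_i-x_{i+1})$, where $s_i$ exchanges $x_i$ and $x_{i+1}$. The \emph{Schubert polynomials} $\Sch_v$, $v\in S_n$, are determined by $\Sch_{w_0}=x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$ and by $\Sch_{vs_i}=\partial_i\Sch_v$ if $v(i)>v(i+1)$. The polynomial $\Sch_v$ is homogeneous of degree $\ell(v)$, and these polynomials form a basis of $\R_n$ (see, e.g., \cite[Chap.~2]{Man}). We denote by $\nabla$ the sum of the partial derivatives with respect to all the variables. The following is \cite[Proposition 1.1]{HPSW}.

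\begin{pro}\label{nabla}
For all $v\in S_n$ we have $\nabla\Sch_v=\sum_{i:\,s_iv<v}i\,\Sch_{s_iv}$.
\end{pro}

The \emph{nilCoxeter algebra} $\Nil(W)$ is the graded $\QQ$-algebra with basis $\{\xi_w:w\in W\}$, where $\deg\xi_w=\ell(w)$, $\xi_u\xi_v=\xi_{uv}$ if $\ell(uv)=\ell(u)+\ell(v)$, and $\xi_u\xi_v=0$ otherwise. We write $\Nil_n:=\Nil(S_n)$ and $\xi_i:=\xi_{s_i}$, and define $h_{n,j}\in\Nil_n$ by
\[
H_n(q):=(1+q\xi_{n-1})\cdots(1+q\xi_2)(1+q\xi_1)=\sum_{j\geq0}h_{n,j}\,q^j.
\]
The next result is due to Fomin and Stanley \cite[\S 2]{FS}.

\begin{pro}\label{commute}
For fixed $n$, the elements $h_{n,j}$ commute with each other.
\end{pro}

We take cohomology with rational coefficients. A morphism $Y\to X$ of complex projective varieties, with $Y$ irreducible, is \emph{semismall} if $\dim(Y\times_XY)\leq\dim Y$. We need the following case of \cite[Theorem 2.3.1]{dCM}.

\begin{thm}\label{lef}
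Let $Y$ be a smooth connected complex projective variety of dimension $N$, whose cohomology ring is generated by classes of divisors. Let $\eta$ be the first Chern class of the pullback of an ample line bundle by a semismall morphism, and let $2k\leq N$. Then $H^{2k}(Y)$ has a decomposition $\bigoplus_{m=0}^kV_m$, orthogonal for the form $\int_Y\alpha\beta\,\eta^{N-2k}$, such that $\dim V_m=\dim H^{2m}(Y)-\dim H^{2m-2}(Y)$ and the form is definite of sign $(-1)^m$ on $V_m$.
\end{thm}

\section{Diameter and Bruhat order}

We begin by showing that it is enough to consider order ideals. The operation used in the proof is the usual two-point symmetrization.

\begin{pro}\label{compression}
For every $A\subseteq W$ there is an order ideal $A'$ of the Bruhat order such that $|A'|=|A|$ and $\diam(A')\leq\diam(A)$.
\end{pro}

\begin{proof}
For $t\in T$ let
\[
A^t:=\{u: u<tu,\ \{u,tu\}\cap A\neq\varnothing\}\cup\{u: tu<u,\ \{u,tu\}\subseteq A\}.
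\]
Then $|A^t|=|A|$. Let $u,v\in A^t$, and note that $d(u,v)=d(tu,tv)$ and $d(u,tv)=d(tu,v)$. If $tu<u$ then $A$ contains both $u$ and $tu$, and one of $v$ and $tv$, so $d(u,v)\leq\diam(A)$. The same holds if $tv<v$. If $u<tu$ and $v<tv$ then $u^{-1}v<u^{-1}tv$ by Lemma \ref{xty}, so $d(u,v)<d(u,tv)$. Hence every element of $\{u,tu\}$ has distance at least $d(u,v)$ from every element of $\{v,tv\}$. Both sets meet $A$, so again $d(u,v)\leq\diam(A)$. Therefore $\diam(A^t)\leq\diam(A)$.

If $A^t\neq A$ then the sum of the lengths of the elements is smaller for $A^t$ than for $A$. So after finitely many such operations we reach a set $A'$ with $(A')^t=A'$ for all $t\in T$. This means that $u\in A'$ and $tu<u$ imply $tu\in A'$, so $A'$ is an order ideal.
\end{proof}

Our next goal is to relate the operator $E$ to the antipodal map $w\mapsto ww_0$. For $v\in S_n$ let $v^+\in S_{n-1}$ be obtained by deleting $n$ from the one-line notation of $v$, and let $v^-\in S_{n-1}$ be obtained by deleting $1$ and subtracting $1$ from the other entries. We write $\hat x_r$ for the list of variables $x_1,\ldots,x_n$ with $x_r$ omitted. The next lemma collects two standard properties of Schubert polynomials, which we prove for completeness.

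\begin{lem}\label{restrict}
Let $n\geq2$, $v\in S_n$ and $r\in[n]$.
\begin{enumerate}
\item If $v(r)=1$ then $\Sch_v=x_1\cdots x_{r-1}\,G$ for a polynomial $G$ such that $G|_{x_r=0}=\Sch_{v^-}(\hat x_r)$.
\item If $v(r)=n$ then $\Sch_v$ has degree less than $n-i$ in $x_i$ for all $i<r$, and the coefficient of $x_r^{n-r}$ in $\Sch_v$ is $\Sch_{v^+}(\hat x_r)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v(n)=1$ then $\Sch_v=x_1\cdots x_{n-1}\Sch_{v^-}$. Indeed, this holds for $v=w_0$, and the general case follows by applying operators $\partial_i$ with $i\leq n-2$. We prove 1 by descending induction on $r$. Let $v(r)=1$ with $r<n$, and let $u:=vs_r$. Then $u(r+1)=1$, $u^-=v^-$ and $\Sch_v=\partial_r\Sch_u$. Writing $\Sch_u=x_1\cdots x_rG'$ we obtain $\Sch_v=x_1\cdots x_{r-1}G$, where
\[
G=\frac{x_rG'-x_{r+1}\,s_rG'}{x_r-x_{r+1}}.
\]
Hence $G|_{x_r=0}=(s_rG')|_{x_r=0}=\Sch_{v^-}(\hat x_r)$.

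Similarly, if $v(1)=n$ then $\Sch_v=x_1^{n-1}\Sch_{v^+}(\hat x_1)$, and we prove 2 by ascending induction. Let $v(r+1)=n$ and $u:=vs_r$, so that $u(r)=n$, $u^+=v^+$ and $\Sch_v=\partial_r\Sch_u$. The operator $\partial_r$ does not increase the degree in $x_i$ for $i<r$. If $x_r^ax_{r+1}^b$ divides a monomial of $\Sch_u$ then $a\leq n-r$ and $b\leq n-r-1$. The polynomial $\partial_r(x_r^ax_{r+1}^b)$ has degree less than $\max\{a,b\}$ in each of $x_r$ and $x_{r+1}$. So it has degree less than $n-r$ in $x_r$. Moreover, the coefficient of $x_{r+1}^{n-r-1}$ in it is $x_r^b$ if $a=n-r$, and is zero otherwise. The result follows.
\end{proof}

Let $\kappa$ be the linear involution of $\R_n$ defined by
\[
\kappa(x_1^{a_1}\cdots x_n^{a_n}):=\prod_{i=1}^nx_i^{\,n-i-a_i}.
\]
For $u,v\in S_n$ we write $u\prec v$ if $u^{-1}$ precedes $v^{-1}$ in lexicographic order. The polynomials $\kappa(\Sch_v)$ are studied in \cite{FGL}. The following statement was suggested by the highest weight structure of Kra\'skiewicz--Pragacz modules found by Watanabe \cite{Wat}; we give a direct proof.

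\begin{pro}\label{triangular}
For all $v\in S_n$,
\[
\kappa(\Sch_v)\in\Sch_{w_0v}+\spn\{\Sch_{w_0u}:u\succ v\}.
\]
\end{pro}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. For $r\in[n+1]$ let $M_r$ be the span of the monomials of $\R_n$ that are divisible by $x_1\cdots x_{r-1}$, and let $M'_r:=\kappa(M_r)$. So $M'_r$ consists of the elements of $\R_n$ that have degree less than $n-i$ in $x_i$ for all $i<r$, and $M_{n+1}=M'_{n+1}=0$. For $r\in[n]$ identify $\R_{n-1}$ with a space of polynomials in the variables $\hat x_r$. Define $\alpha_r:M_r\to\R_{n-1}$ by dividing by $x_1\cdots x_{r-1}$ and then setting $x_r=0$, and $\beta_r:M'_r\to\R_{n-1}$ by taking the coefficient of $x_r^{n-r}$. One checks on monomials that $\beta_r\circ\kappa=\kappa\circ\alpha_r$, and that $\beta_r$ is surjective with kernel $M'_{r+1}$. In particular $\dim M'_r=(n-r+1)\,(n-1)!$.

We have $u(r)=1$ if and only if $(w_0u)(r)=n$. So, by Lemma \ref{restrict}, the polynomials $\Sch_{w_0u}$ with $u^{-1}(1)\geq r$ lie in $M'_r$, and therefore form a basis of it. By the same lemma, if $u^{-1}(1)=r$ then $\Sch_u\in M_r$ and
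\[
\alpha_r(\Sch_u)=\Sch_{u^-},\qquad\beta_r(\Sch_{w_0u})=\Sch_{w_0'u^-},
\]
where $w_0'$ is the longest element of $S_{n-1}$.

Now let $r:=v^{-1}(1)$. Then $\kappa(\Sch_v)=\sum_uc_u\Sch_{w_0u}$, the sum being over all $u$ with $u^{-1}(1)\geq r$. If $u^{-1}(1)>r$ then $u\succ v$. Applying $\beta_r$ we get
\[
\kappa(\Sch_{v^-})=\sum_{u^{-1}(1)=r}c_u\Sch_{w_0'u^-}.
\]
The map $u\mapsto u^-$ is a bijection from $\{u:u^{-1}(1)=r\}$ to $S_{n-1}$, and it preserves $\prec$. By induction, $c_v=1$, and $c_u=0$ if $u\prec v$.
\end{proof}

The following consequence is what allows us to find, in a given set, two elements that are far apart.

\begin{pro}\label{antipode}
Let $m\leq N/2$ and $a\in P_m$, $a\neq0$. Then there is $u\in\supp(a)$ such that $uw_0\in\supp(E^{N-2m}(a))$.
\end{pro}

\begin{proof}
Let $\R:=\R_{n_1}\otimes\cdots\otimes\R_{n_p}$, regarded as a space of polynomials in $p$ disjoint sets of variables. For $v=(v_1,\ldots,v_p)\in W$ let $\Sch_v:=\Sch_{v_1}\otimes\cdots\otimes\Sch_{v_p}$, and let $\kappa$ act on all the factors. Define a linear isomorphism $\Phi:\QQ W\to\R$ by $\Phi(w):=\Sch_{w^{-1}w_0}$. By Proposition \ref{nabla} we have $\Phi\circ E=\nabla\circ\Phi$. Also, $\Phi(ww_0)=\Sch_{w_0v}$ if $v=w^{-1}w_0$. Hence, by Proposition \ref{triangular} applied to each factor, there is a total order $\sqsubset$ on $W$ such that
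\begin{equation}\label{tri}
\kappa(\Phi(u))\in\Phi(uw_0)+\spn\{\Phi(ww_0):u\sqsubset w\}\qquad\mbox{for all }u\in W.
\end{equation}

The polynomials of degree at most $c$ in one variable $x$ form an irreducible representation of $SL_2$, acting by fractional linear substitutions. In it $x^i$ has weight $2i-c$, the derivative is the lowering operator, and a Weyl element acts by $G(x)\mapsto x^cG(-1/x)$. The space $\R$ is a tensor product of such representations. So it is a representation of $SL_2$ in which a homogeneous polynomial of degree $i$ has weight $2i-N$, the lowering operator is $\nabla$, and a Weyl element acts on each homogeneous component as $\pm\kappa$.

The polynomial $\Phi(a)$ has weight $N-2m\geq0$ and is annihilated by $\nabla^{N-2m+1}$, so it is a highest weight vector. The Weyl element therefore sends it to a nonzero multiple of $\nabla^{N-2m}\Phi(a)$. In other words,
\[
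\kappa(\Phi(a))=\gamma\,\Phi(E^{N-2m}(a))
\]
for some $\gamma\neq0$. Let $u$ be the smallest element of $\supp(a)$ with respect to $\sqsubset$. By \eqref{tri}, the coefficient of $\Phi(uw_0)$ on the left-hand side is the coefficient of $u$ in $a$, which is not zero.
\end{proof}

We now come to the main result of this section. For $W=S_2\times\cdots\times S_2$ it is an inequality of Katona \cite{Kat}.

\begin{thm}\label{ranks}
Let $A$ be an order ideal of the Bruhat order with $\diam(A)\leq D<N$, and let $0\leq i\leq j$ be such that $i+j=D+1$. Then
\[
|A_i|+|A_j|\leq f_i.
\]
\end{thm}

\begin{proof}
We claim that $E^{N-D-1}$ is injective on $\QQ A_j$. Let $a\in\QQ A_j$, $a\neq0$. By \eqref{lefdec} we may write
\[
a=E^{j-m}(a_m)+\sum_{k>m}E^{j-k}(a_k),
\]
where $a_k\in P_k$, $a_m\neq0$, and all indices are at most $\min\{j,N-j\}$. Then $F^{j-m}(a)$ is a nonzero multiple of $a_m$. Since $A$ is an order ideal, $\QQ A$ is stable under $F$ by Theorem \ref{sl2}. Hence $\supp(a_m)\subseteq A_m$. On the other hand, $N-m-k>N-2k$ if $k>m$, so
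\begin{equation}\label{top}
E^{N-m-j}(a)=E^{N-2m}(a_m)\neq0.
\end{equation}
By Proposition \ref{antipode} there is $u\in A_m$ such that $uw_0\in\supp(E^{N-m-j}(a))$. By the definition of $E$, there is then $v\in\supp(a)\subseteq A_j$ such that $v\leq_Ruw_0$. So, by \eqref{disjoint},
\[
m+j=d(u,v)\leq D.
\]
Therefore $N-m-j>N-D-1$, and \eqref{top} implies that $E^{N-D-1}(a)\neq0$. This proves the claim.

The image $E^{N-D-1}(\QQ A_j)$ is contained in the span of the elements $uw_0$ such that $u\in W_i$ and $v\leq_Ruw_0$ for some $v\in A_j$. For such $u$ and $v$ we have $d(u,v)=i+j>D$ by \eqref{disjoint}, so $u\notin A$. Hence $|A_j|\leq f_i-|A_i|$.
\end{proof}

\begin{thm}\label{even}
Let $A\subseteq W$ be such that $\diam(A)\leq2r<N$. Then $|A|\leq|K_{2r}|$.
\end{thm}

\begin{proof}
By Proposition \ref{compression} we may assume that $A$ is a nonempty order ideal of the Bruhat order. Then $e\in A$, so $A_k=\varnothing$ for $k>2r$. By Theorem \ref{ranks} and \eqref{sizes},
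\[
|A|=\sum_{i=0}^r\left(|A_i|+|A_{2r+1-i}|\right)\leq\sum_{i=0}^rf_i=|K_{2r}|.\qedhere
\]
\end{proof}

\begin{rmk}\label{harper}
Kleitman's theorem for subsets can be deduced from Harper's theorem \cite{Har}, by which a ball has the smallest neighborhood among all sets of its size. The analogue of Harper's theorem is false for permutations. In $S_4$ both $K_2$ and $\{e,s_1,s_3,s_1s_3\}$ have four elements. There are $9$ permutations at distance at most $1$ from the first set, but only $8$ at distance at most $1$ from the second.
\end{rmk}

\section{Intersecting families and weak order}

If $D=2r+1$ then Theorem \ref{ranks} pairs all the ranks except $r+1$, where the bound that it gives is not good enough. In this section we obtain the correct bound by computing the signature of a bilinear form.

Let $a\mapsto a^*$ be the antiautomorphism of $\Nil(W)$ such that $\xi_w^*=\xi_{w^{-1}}$, and let $\int a$ be the coefficient of $\xi_{w_0}$ in $a$. We define
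\[
\langle a,a'\rangle:=\int a^*a',\qquad\theta:=\sum_{s\in S}\xi_s.
\]
Then $\langle\xi_u,\xi_v\rangle$ is $1$ if $v=uw_0$ and $0$ otherwise, so this form is symmetric and nondegenerate. For $s\in S$ we have $\int a\xi_s=\int\xi_{w_0sw_0}\,a$, and conjugation by $w_0$ permutes $S$. Hence
\begin{equation}\label{adjoint}
\langle a\theta,a'\rangle=\langle a,a'\theta\rangle .
\end{equation}
If $W=S_n$ we write $\langle\ ,\ \rangle_n$ for the form and $\theta_n$ for $\theta$. Note that $\theta_n=h_{n,1}$.

Let $n\geq2$, and regard $\Nil_{n-1}$ as the subalgebra of $\Nil_n$ generated by $\xi_1,\ldots,\xi_{n-2}$. Define a linear operator $\delta$ on $\Nil_n$ by $\delta(a):=a\theta_n-\theta_{n-1}a$, and let $b_j:=\delta^j(1)$ for $j\geq0$. So $b_j$ is homogeneous of degree $j$. The next lemma shows that these elements behave like the powers of the tautological class of a projective bundle.

\begin{lem}\label{bundle}
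Let $n\geq2$.
\begin{enumerate}
\item For all $i\geq0$ we have $b_i\,H_n(q)=H_{n-1}(q)\sum_{j\geq0}b_{i+j}\,q^j$.
\item The elements $b_0,\ldots,b_{n-1}$ form a basis of $\Nil_n$ as a left $\Nil_{n-1}$-module, and $\sum_ih_{n-1,i}\,b_{m-i}=0$ for all $m\geq n$.
\item Define $\varepsilon_j\in\Nil_{n-1}$ by $\varepsilon_j=0$ for $j<n-1$, $\varepsilon_{n-1}=1$, and $\sum_ih_{n-1,i}\,\varepsilon_{m-i}=0$ for $m\geq n$. Then
\[
\langle ab_i,a'b_j\rangle_n=\langle a,a'\varepsilon_{i+j}\rangle_{n-1}
\]
for all $a,a'\in\Nil_{n-1}$ and $i,j\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{commute}, $H_n(q)$ commutes with $\theta_n$ and $H_{n-1}(q)$ commutes with $\theta_{n-1}$. Hence, for all $a\in\Nil_n$,
\[
\delta(aH_n(q))=\delta(a)H_n(q),\qquad\delta(H_{n-1}(q)a)=H_{n-1}(q)\delta(a).
\]
Since $\delta(1)=\xi_{n-1}$ and $\xi_{n-1}^2=0$, we obtain
\[
(1-q\delta)(H_n(q))=(1-q\xi_{n-1})H_n(q)=H_{n-1}(q).
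\]
Therefore $H_n(q)=\sum_jq^j\delta^j(H_{n-1}(q))=H_{n-1}(q)\sum_jb_jq^j$. Applying $\delta^i$ gives 1.

The case $i=0$ of part 1 says that
\begin{equation}\label{hb}
h_{n,m}=\sum_ih_{n-1,i}\,b_{m-i}.
\end{equation}
The left-hand side vanishes for $m\geq n$, which gives the relations in 2. For $0\leq m\leq n-1$ let $y_m:=\xi_{n-1}\xi_{n-2}\cdots\xi_{n-m}$, with $y_0=1$. These elements correspond to the minimal representatives of the cosets $S_{n-1}w$, so they form a basis of $\Nil_n$ as a left $\Nil_{n-1}$-module. The element $h_{n,m}$ is the sum of all products of $m$ generators with decreasing indices. One of these products is $y_m$. Each of the others has the form $y_ka$, where $k<m$ and $a$ is a product of generators with indices at most $n-k-2$, so it equals $ay_k$. By \eqref{hb} and induction on $m$ we conclude that
\begin{equation}\label{by}
b_m\in y_m+\sum_{k<m}\Nil_{n-1}\,y_k\qquad(0\leq m\leq n-1).
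\end{equation}
This proves 2.

For $a,a'\in\Nil_{n-1}$ we have $\langle ab_i,a'b_j\rangle_n=\int b_i^*(a^*a')b_j$, which is a linear function of $a^*a'$. Since $\langle\ ,\ \rangle_{n-1}$ is nondegenerate, there is a unique $\varepsilon_{i,j}\in\Nil_{n-1}$ such that
\[
\langle ab_i,a'b_j\rangle_n=\langle a,a'\varepsilon_{i,j}\rangle_{n-1}
\]
for all $a,a'$. The top basis element of $\Nil_n$ is the product of the top basis element of $\Nil_{n-1}$ and $y_{n-1}$. So, by \eqref{by}, $\varepsilon_{0,j}=\varepsilon_j$ for $j\leq n-1$. By part 2 the elements $\varepsilon_{0,j}$ satisfy the same recurrence as the $\varepsilon_j$, so $\varepsilon_{0,j}=\varepsilon_j$ for all $j$. Now substitute $b_k\theta_n=b_{k+1}+\theta_{n-1}b_k$ in both sides of the equality
\[
\langle ab_i\theta_n,a'b_j\rangle_n=\langle ab_i,a'b_j\theta_n\rangle_n .
\]
Using \eqref{adjoint} in $\Nil_{n-1}$, we obtain
\[
\varepsilon_{i+1,j}+\varepsilon_{i,j}\,\theta_{n-1}=\varepsilon_{i,j+1}+\theta_{n-1}\,\varepsilon_{i,j}.
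\]
Each $\varepsilon_j$ is a polynomial in the $h_{n-1,i}$, and hence commutes with $\theta_{n-1}$. By induction on $i$ it follows that $\varepsilon_{i,j}=\varepsilon_{i+j}$.
\end{proof}

Fix a chain of subspaces $\CC^2\subset\CC^4\subset\cdots$, and let
\[
Y_n:=\{(0=L_0\subset L_1\subset\cdots\subset L_{n-1}):\dim L_k=k,\ L_k\subseteq\CC^{2k}\mbox{ for all }k\}.
\]
Let $Q_n$ be the vector bundle $\CC^{2n-2}/L_{n-1}$ on $Y_n$. The variety $Y_1$ is a point. For $n\geq2$, the projection $\pi:Y_n\to Y_{n-1}$ is the bundle of lines in $\CC^{2n-2}/L_{n-2}\simeq Q_{n-1}\oplus\CC^2$, which has rank $n$. So $Y_n$ is a smooth connected projective variety of dimension $\binom n2$, and its cohomology is generated by classes of divisors.

\begin{pro}\label{iso}
There is a linear isomorphism $\psi_n:H^*(Y_n)\to\Nil_n$, which maps $H^{2k}(Y_n)$ onto the component of degree $k$, such that
\[
\psi_n(\alpha\,c_j(Q_n))=\psi_n(\alpha)\,h_{n,j},\qquad
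\int_{Y_n}\alpha\beta=\langle\psi_n(\alpha),\psi_n(\beta)\rangle_n
\]
for all $\alpha,\beta\in H^*(Y_n)$ and $j\geq0$.
\end{pro}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Let $\zeta$ be the first Chern class of the dual of $L_{n-1}/L_{n-2}$. By the projective bundle formula, $H^*(Y_n)$ is a free $H^*(Y_{n-1})$-module with basis $1,\zeta,\ldots,\zeta^{n-1}$, and
\begin{equation}\label{pb}
\sum_ic_i(Q_{n-1})\,\zeta^{m-i}=0\qquad(m\geq n).
\end{equation}
Moreover $\pi_*(\zeta^j)=0$ for $j<n-1$ and $\pi_*(\zeta^{n-1})=1$. For $\alpha\in H^*(Y_{n-1})$ and $0\leq j\leq n-1$ define
\begin{equation}\label{psi}
\psi_n(\alpha\zeta^j):=\psi_{n-1}(\alpha)\,b_j .
\end{equation}
By part 2 of Lemma \ref{bundle}, $\psi_n$ is an isomorphism. Comparing the relations in that lemma with \eqref{pb}, and using the induction hypothesis, we see that \eqref{psi} holds for all $j\geq0$.

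By the Whitney formula,
\[
\sum_jc_j(Q_n)q^j=\Big(\sum_jc_j(Q_{n-1})q^j\Big)\Big(\sum_j\zeta^jq^j\Big).
\]
Therefore, by part 1 of Lemma \ref{bundle},
\[
\sum_j\psi_n(\alpha\zeta^ic_j(Q_n))\,q^j=\psi_{n-1}(\alpha)H_{n-1}(q)\sum_jb_{i+j}q^j=\psi_n(\alpha\zeta^i)H_n(q).
\]
This is the first equality. By \eqref{pb}, the classes $\pi_*(\zeta^j)$ satisfy the recurrence that defines the $\varepsilon_j$, with $c_i(Q_{n-1})$ in place of $h_{n-1,i}$. Hence $\psi_{n-1}(\beta\,\pi_*(\zeta^j))=\psi_{n-1}(\beta)\varepsilon_j$ for all $\beta\in H^*(Y_{n-1})$, and
\[
\int_{Y_n}\alpha\zeta^i\,\beta\zeta^j=\int_{Y_{n-1}}\alpha\beta\,\pi_*(\zeta^{i+j})
=\langle\psi_{n-1}(\alpha),\psi_{n-1}(\beta)\varepsilon_{i+j}\rangle_{n-1}.
\]
The second equality now follows from part 3 of Lemma \ref{bundle}.
\end{proof}

Let $\rho_n$ be the map from $Y_n$ to the Grassmannian of $(n-1)$-dimensional subspaces of $\CC^{2n-2}$ that sends a chain to $L_{n-1}$. The class $c_1(Q_n)$ is the pullback by $\rho_n$ of the ample Pl\"ucker class. The map $\rho_n$ is a resolution of a Schubert variety, of the kind considered by Zelevinsky \cite{Zel}. We verify directly the property that we need.

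\begin{lem}\label{semismall}
The map $\rho_n$ is semismall.
\end{lem}

\begin{proof}
Let $Z_k(m)$ be the set of pairs $(L,L')\in Y_{k+1}\times Y_{k+1}$ such that $\dim(L_k\cap L'_k)=m$. We show by induction on $k$ that
\begin{equation}\label{dim}
\dim Z_k(m)\leq k(k+1)-\binom{m+1}{2}.
\end{equation}
For $k=m=n-1$ this is the assertion of the lemma, and for $k=0$ it is trivial.

Fix a pair in $Z_{k-1}(m')$ and extend it by choosing first $L_k$ and then $L'_k$. Each choice is a point of a projective space of dimension $k$. The number $m'':=\dim(L_k\cap L'_{k-1})$ is $m'$ or $m'+1$. It is $m'+1$ exactly when $L_k\subseteq L_{k-1}+L'_{k-1}$. This sum has codimension $m'+2$ in $\CC^{2k}$, so the condition has codimension greater than $m''$. In the same way, $m:=\dim(L_k\cap L'_k)$ is $m''$ or $m''+1$. It is $m''+1$ exactly when $L'_k\subseteq L_k+L'_{k-1}$, and this condition has codimension $m''+1=m$.

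Thus a choice that raises the dimension of the intersection to a value $c$ is subject to a condition of codimension at least $c$. It follows that the extensions that lie in $Z_k(m)$ form a set of dimension at most $2k-\binom{m+1}2+\binom{m'+1}2$. Adding the bound for $\dim Z_{k-1}(m')$ gives \eqref{dim}.
\end{proof}

\begin{thm}\label{HR}
Let $0\leq k\leq N/2$. The symmetric bilinear form
\[
B_k(a,a'):=(-1)^k\langle a,a'\theta^{N-2k}\rangle
\]
on the component of degree $k$ of $\Nil(W)$ is nondegenerate, with $g_k$ positive and $g_{k-1}$ negative eigenvalues.
\end{thm}

\begin{proof}
Let $Y:=Y_{n_1}\times\cdots\times Y_{n_p}$, and let $\eta$ be the sum of the pullbacks to $Y$ of the classes $c_1(Q_{n_a})$. By Lemma \ref{semismall} the product of the maps $\rho_{n_a}$ is semismall, and $\eta$ is the pullback by this product of an ample class. By Proposition \ref{iso} and the K\"unneth formula we may identify $H^*(Y)$ with $\Nil(W)=\Nil_{n_1}\otimes\cdots\otimes\Nil_{n_p}$. Under this identification, multiplication by $\eta$ is right multiplication by $\theta$, and the intersection form is $\langle\ ,\ \rangle$. By Theorem \ref{lef}, $B_k$ is nondegenerate and has
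\[
\sum_{m\leq k,\ m\equiv k\ (\mathrm{mod}\ 2)}(f_m-f_{m-1})=g_k
\]
positive eigenvalues. The remaining $f_k-g_k=g_{k-1}$ eigenvalues are negative.
\end{proof}

We can now prove the analogue of the Erd\H{o}s--Ko--Rado theorem.

\begin{thm}\label{ekr}
Let $1\leq k\leq N/2$, and let $A\subseteq W_k$ be such that $T_L(u)\cap T_L(v)\neq\varnothing$ for all $u,v\in A$. Then $|A|\leq g_{k-1}$. Equality holds for $A=\{w\in W_k:s\in T_L(w)\}$, for any $s\in S$.
\end{thm}

\begin{proof}
If $u,v\in A$ then $\ell(u^{-1}v)<\ell(u)+\ell(v)$ by \eqref{disjoint}, so $\xi_u^*\xi_v=0$. Hence $B_k$ vanishes identically on the span of $\{\xi_u:u\in A\}$. This span must meet trivially a subspace on which $B_k$ is positive definite. So $|A|\leq f_k-g_k=g_{k-1}$ by Theorem \ref{HR}. The last statement is \eqref{star}.
\end{proof}

The following is our main result. For $W=S_n$ it proves the conjecture of \cite{BE}, and for $W=S_2\times\cdots\times S_2$ it is Kleitman's theorem.

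\begin{thm}\label{main}
Let $0\leq D<N$. The largest size of a subset of $W$ of diameter at most $D$ is $|K_D|$, that is,
\[
[q^r]\,\frac{W(q)}{1-q}\quad\mbox{if } D=2r,\qquad
2\,[q^r]\,\frac{W(q)}{1-q^2}\quad\mbox{if } D=2r+1.
\]
\end{thm}

\begin{proof}
We know that $\diam(K_D)\leq D$, and the size of $K_D$ is given by \eqref{sizes}. By Theorem \ref{even} it remains to prove the upper bound for $D=2r+1$. Let $\diam(A)\leq2r+1$. By Proposition \ref{compression} we may assume that $A$ is a nonempty order ideal of the Bruhat order, so $A_k=\varnothing$ for $k>2r+1$. If $u,v\in A_{r+1}$ then $d(u,v)<\ell(u)+\ell(v)$, so $T_L(u)\cap T_L(v)\neq\varnothing$. Since $2(r+1)\leq N$, Theorem \ref{ekr} gives $|A_{r+1}|\leq g_r$. Therefore, by Theorem \ref{ranks},
\[
|A|=|A_{r+1}|+\sum_{i=0}^r\left(|A_i|+|A_{2r+2-i}|\right)\leq g_r+\sum_{i=0}^rf_i=|K_{2r+1}|.\qedhere
\]
\end{proof}

\begin{exm}
For $W=S_5$ we have $(f_0,\ldots,f_4)=(1,4,9,15,20)$ and $(g_0,\ldots,g_4)=(1,3,6,9,11)$. So the largest sets of diameter at most $0,1,\ldots,9$ have, respectively, $1$, $2$, $5$, $8$, $14$, $20$, $29$, $38$, $49$ and $60$ elements.
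\end{exm}

\section{Intersection theorems and Wachs permutations}

We first deduce the analogue of Katona's intersection theorem \cite{Kat}.

\begin{cor}
Let $1\leq t\leq N$. The largest size of a set $A\subseteq W$ such that $|T_L(u)\cap T_L(v)|\geq t$ for all $u,v\in A$ is $|K_{N-t}|$.
\end{cor}

\begin{proof}
Such a set has diameter at most $N-t$, so the upper bound follows from Theorem \ref{main}. If $u,v\in K_{N-t}$ then, by \eqref{union},
\[
|T_L(uw_0)\cap T_L(vw_0)|=N-|T_L(u)\cup T_L(v)|\geq t.
\]
So the bound is attained by $\{uw_0:u\in K_{N-t}\}$.
\end{proof}

In \cite{FHKM} a set of permutations is called intersecting if the meet of any two of its elements in the weak order is different from the identity. The next result removes the hypothesis, made there, that $n$ is large with respect to $k$.

\begin{cor}
Let $1\leq k\leq\frac12\binom n2$. The largest size of an intersecting set of permutations of length $k$ in $S_n$ is $[q^{k-1}]\,\frac{[n]_q!}{1+q}$. It is attained by the set of all permutations of length $k$ that lie above a given atom of the weak order.
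\end{cor}

\begin{proof}
If the meet of $u$ and $v$ is not $e$ then $s\leq_Ru$ and $s\leq_Rv$ for some $s\in S$, that is, $s\in T_L(u)\cap T_L(v)$. The result follows from Theorem \ref{ekr}, since $\sum_kg_kq^k=W(q)/(1+q)$.
\end{proof}

A permutation in $S_n$ is a \emph{Wachs permutation} if the values $2i-1$ and $2i$ are adjacent in its one-line notation for all $i\leq n/2$. Let $\W(S_n)$ be the set of these permutations.

\begin{cor}
Let $0\leq D<\binom{\lceil n/2\rceil}{2}+\lfloor n/2\rfloor$. The largest size of a set of diameter at most $D$ in the Hasse diagram of $(\W(S_n),\leq_R)$ is given by the formulas of Theorem \ref{main}, with
\[
W(q)=(1+q)^{\lfloor n/2\rfloor}\,\big[\lceil n/2\rceil\big]_q!.
\]
\end{cor}

\begin{proof}
By \cite[Theorem 5.3]{BS}, the poset $(\W(S_n),\leq_R)$ is the direct product of the weak order of $S_{\lceil n/2\rceil}$ and a Boolean algebra of rank $\lfloor n/2\rfloor$. So it is isomorphic to the weak order of $W=S_{\lceil n/2\rceil}\times S_2^{\lfloor n/2\rfloor}$, whose Hasse diagram has $d$ as its distance function.
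\end{proof}

\section{Open problems}

The sets $K_D$ are defined in any finite Coxeter group, and the proof of Proposition \ref{compression} is valid there. Our proof of Theorem \ref{ranks} is limited to type $A$, because it needs the operator $F$ to preserve the span of every order ideal of the Bruhat order, and it needs Proposition \ref{triangular}.

\begin{prob}
Does Theorem \ref{main} hold for every finite Coxeter group?
\end{prob}

By \cite[Theorem 5.1]{BS}, a positive answer for the direct products of a hyperoctahedral group with copies of $S_2$ would apply to signed Wachs permutations.

We have not classified the sets of maximum size, and they are not always translates of $K_D$. In $S_4$, the subgroup generated by $s_1$ and $s_3$ has diameter $2$ and $|K_2|=4$ elements, and the subgroup generated by $s_1$ and $s_2$ has diameter $3$ and $|K_3|=6$ elements.

\begin{prob}
For $D\leq\binom n2-2$, determine all subsets of $S_n$ of diameter at most $D$ that have $|K_D|$ elements.
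\end{prob}

Finally, Theorem \ref{ekr} is the case $t=1$ of the following question, whose analogue for subsets is answered by the theorem of Ahlswede and Khachatrian \cite{AK}.

\begin{prob}
Given $n$, $k$ and $t$, what is the largest size of a set $A$ of permutations of length $k$ in $S_n$ such that $|T_L(u)\cap T_L(v)|\geq t$ for all $u,v\in A$?
\end{prob}

\end{document}
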